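\documentclass[11pt]{article}
\usepackage[a4paper]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\fH}{\mathfrak H}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fF}{\mathfrak F}
\newcommand{\fT}{\mathfrak T}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cW}{\mathcal W}
\newcommand{\sT}{\mathsf T}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title{\textsc{Resonances and the Scattering Matrix at all Energies\\ in the massive $P(\phi)_2$ Model}}
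\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The $P(\phi)_2$ model describes massive bosons with a local, Lorentz invariant interaction in two space-time dimensions. For the massive Spin-Boson model, the scattering matrix was related to the resonance, to leading order in the coupling, in \cite{BDFH}. We prove an exact relation of this kind for weakly coupled $P(\phi)_2$, without cutoffs and at all energies for one fixed coupling. The resolvent of the mass operator and the elastic two-particle scattering amplitude continue meromorphically through the continuum, away from a closed countable set of thresholds. The poles of the amplitude are resonances. An unstable particle lying above arbitrarily many inelastic thresholds produces a Breit-Wigner line. The proof is a Balslev-Combes theory for a relativistic quantum field. Dilations change the vacuum, so they cannot be implemented on the physical Hilbert space. We realize them on a transfer operator with complex couplings, and locate its spectrum by combining an HVZ theorem with the Ward identities for rotations and scaling.
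\end{abstract}

\section{Introduction}

The $P(\phi)_2$ model is the basic example of an interacting field that obeys the Wightman axioms. Its particles are created and destroyed in collisions, and they may bind or decay. In S-matrix theory one postulates that the amplitudes of such a model continue through the physical cut between thresholds, and that unstable particles are poles of the continuation.

For Schr\"odinger operators, statements of this type follow from complex dilation \cite{AC,BC,Si}. The method was extended to atoms coupled to a quantized field in \cite{BFS}. Ballesteros, Deckert and H\"anle \cite{BDH1,BDH2} used it to express the one-boson scattering matrix of the massless Spin-Boson model through the dilated resolvent. Together with Faupin they treated massive bosons \cite{BDFH}, for which a branch of dilated spectrum starts at every multi-boson threshold. Assuming that the excited level is not a threshold, they obtained the Lorentzian line shape to leading order from Mourre theory. They present these results as steps towards a counterpart of \cite{Si} in quantum field theory. Here we prove such a counterpart for a relativistic model.

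For weakly coupled $P(\phi)_2$, the known results concern low energies. The one-particle spectrum was found in \cite{GJS}. The two-particle region was analyzed with the Bethe-Salpeter equation in \cite{SZ,DE}, and the three-particle region in \cite{CD}. The program of going further by means of irreducible kernels is described in \cite{Ia}. A recent use of Mourre theory in relativistic field theory \cite{Kr} also stays essentially below the three-particle threshold. We know of no earlier continuation to unphysical sheets at all energies in a relativistic model with particle production.

Dilating space-time by $e^\theta$ is the same as multiplying the masses by $e^\theta$ and the coupling by $e^{2\theta}$. The Schwinger functions are holomorphic in these parameters; compare \cite{EMS}. However, different real $\theta$ give different vacua, and for complex $\theta$ there is no physical Hilbert space. Moreover, no perturbation argument can control the spectrum at energies of order $1/\lambda$ and beyond.

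We construct a transfer operator on one auxiliary space for all small complex $\theta$. It is a cluster operator in the sense of Malyshev and Minlos \cite{MM}. The vacuum is removed by exponentials of commuting creation operators, as in \cite{Ya}. Weak coupling serves for this construction. The spectral analysis that follows is not perturbative. A geometric HVZ argument (see \cite{CFKS} for the $N$-body case) reduces the essential spectrum to sums of lower spectral points. Two Ward identities then fix how every discrete eigenvalue depends on the momentum and on $\theta$.

The paper is organized as follows. Sections \ref{s:model}--\ref{s:scat} introduce the model, its vacuum sector and the scattering amplitude. Section \ref{s:main} states the results. Section \ref{s:tech} contains the spectral theory, and Section \ref{s:proof} the proofs of the main results. The transfer operator is constructed in Section \ref{s:constr} and in the Appendix.

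\subsection{Definition of the $P(\phi)_2$ model}\label{s:model}

Fix $n\ge1$ and masses $0<m_1<m_2\le\dots\le m_n$. Let $\cP$ be a real polynomial on $\R^n$ of degree $2\nu\ge4$ whose part of top degree is positive on the unit sphere. On a circle of length $L$ the Hamiltonian is
\begin{equation}
H_L=H_{0,L}+\lambda\int :\!\cP(\phi(x))\!:\,dx,\qquad \lambda\ge0 .
\end{equation}
Here $H_{0,L}$ describes free scalar fields $\phi=(\phi_1,\dots,\phi_n)$ with the given masses. Wick ordering refers to these free fields on the line.

Euclidean points are written $y=(\tau,x)$. We denote by $\fF$ the linear span of the functions
\begin{equation}\label{F}
F=e^{i\phi(f_0)}\phi(f_1)\cdots\phi(f_r),\qquad f_i\in C_c^\infty(\{\tau>0\};\R^n),
\end{equation}
of the Euclidean field. We write $F_y$ for the translate of $F$ and $\Theta F$ for its reflection in $\tau=0$. The function $F^s$ is obtained by replacing $\phi(y)$ with $\phi(e^sy)$.

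\subsection{Ground state}

We use the following standard consequences of the cluster expansion \cite{GJS,GJ}. They are usually written for one component and a space cutoff. The expansion applies equally to several components and to periodic boundary conditions, with the same limit.

\begin{proposition}[Vacuum sector]\label{p:gs}
For small $\lambda$, the Euclidean ground state expectations of $H_L$ converge as $L\to\infty$. The limit $\langle\cdot\rangle$ satisfies the Osterwalder-Schrader axioms. The associated Hilbert space carries a representation of the Poincar\'e group with energy $H$, momentum $P$, boost generator $K$ and a unique vacuum $\Omega$. The lowest mass $m_*>0$ is isolated and simple, and $\phi_1\Omega$ has a nonzero component on its mass shell.
\end{proposition}

Each $F\in\fF$ defines a vector, whose projection onto $\Omega^\perp$ we call $\psi_F$. The truncated correlations are
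\[
\langle\Theta\bar F;F'_y\rangle=\langle\psi_F,e^{-\tau H-ixP}\psi_{F'}\rangle .
\]
Euclidean rotations act as imaginary boosts. Hence $\psi_F$ is an analytic vector for $K$, and $K\psi_F=\psi_{F'}$ for some $F'\in\fF$.

By the Stone-von Neumann theorem, $\Omega^\perp=L^2(\R,d\beta;\mathfrak k)$ with $H=M\cosh\beta$ and $P=M\sinh\beta$. The \emph{mass operator} $M$ acts on $\mathfrak k$, and boosts shift $\beta$. Passing to the variable $p=M\sinh\beta$, we regard $\psi_F$ as a continuous $\mathfrak k$-valued function of $p$. In this picture $H$ acts as $H_p=(p^2+M^2)^{1/2}$, and
\[
\|\psi_F(0)\|\le C(\|\psi_F\|+\|K\psi_F\|).
\]
The vectors $\psi_F(0)$ are dense in $\mathfrak k$. Indeed, if $\xi$ is orthogonal to all of them, the pairing of $M^{-1/2}\xi$ with $\psi_F$ is an analytic function of $\beta$ whose derivatives at $0$ all vanish. It therefore vanishes for every $F$, and $\xi=0$.

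\subsection{Scattering theory}\label{s:scat}

Put $\omega(p)=(p^2+m_*^2)^{1/2}$. For smooth one-particle wave packets $\psi_1,\psi_2$ with disjoint compact momentum supports, the Haag-Ruelle approximants converge strongly to outgoing and incoming states $\psi_1\times^\pm\psi_2$ \cite{He}. In one space dimension an elastic collision preserves both momenta. By Lorentz invariance there is thus a function $S$ on $(2m_*,\infty)$ such that
\begin{equation}\label{Sdef}
\langle\psi_1'\times^+\psi_2',\psi_1\times^-\psi_2\rangle
=\langle\psi_1'\times^-\psi_2',S(M)\,\psi_1\times^-\psi_2\rangle .
\end{equation}
We have $|S|\le1$, and $1-|S|^2$ is the probability that the collision is inelastic.

\section{Main result}\label{s:main}

\begin{definition}
The set $\fT$ of thresholds consists of all sums of two or more eigenvalues of $M$, with repetitions allowed. The dilation analytic vectors are
\[
\xi_F=\int_\R e^{-s^2}\psi_{F^s}(0)\,ds,\qquad F\in\fF .
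\]
\end{definition}

The integral converges, because the standard bounds on the Schwinger functions give $\|\psi_{F^s}(0)\|\le Ce^{C|s|}$.

\begin{theorem}[Resonances]\label{t:res}
There are $\lambda_0,\alpha_0>0$ such that the following holds for $0\le\lambda\le\lambda_0$ and $0<\alpha\le\alpha_0$.
\begin{enumerate}
\item[(i)] The set $\fT$ is closed and countable. The eigenvalues of $M$ outside $\fT$ have finite multiplicity and can accumulate only in $\fT$. There is no singular continuous spectrum.
\item[(ii)] The vectors $\xi_F$ are dense in $\mathfrak k$. There is a connected open set
\[
\cO_\alpha\supset\{\Im z>0\}\cup(\R\setminus\fT)
\]
to which all functions $\langle\xi_F,(M-z)^{-1}\xi_{F'}\rangle$ continue meromorphically from $\Im z>0$. Together their poles form a discrete subset $\mathcal R_\alpha$ of $\cO_\alpha$.
\item[(iii)] The real points of $\mathcal R_\alpha$ are the eigenvalues of $M$ outside $\fT$. The other points, called resonances, satisfy $-\alpha\le\arg z<0$.
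\item[(iv)] The propagator of each $\phi_i$ continues to $\cO_\alpha\cap\{\Re z>0\}$, with poles in $\mathcal R_\alpha$. In particular, the density of its K\"all\'en-Lehmann measure is real analytic outside $\fT$.
\end{enumerate}
\end{theorem}

The proof identifies $\mathcal R_\alpha$ with the poles of a dilated resolvent $R(e^{i\alpha}z,0)$, defined in \eqref{ZR}. They are eigenvalues of finite multiplicity.

\begin{theorem}[Scattering formula]\label{t:scat}
Let $0\le\lambda\le\lambda_0$ and let $I\subset(2m_*,\infty)$ be any compact interval. There are a complex neighborhood $\mathcal V$ of $I$ and $\alpha_I>0$, both locally uniform in $\lambda$, with the following property. For $0<\alpha\le\alpha_I$ and almost all $z\in I$,
\begin{equation}\label{Sform}
S(z)=a(z)+\big(w'(z),R(e^{i\alpha}z,0)\,w(z)\big),
\end{equation}
where the function $a$ and the vectors $w,w'$ are holomorphic on $\mathcal V$. Hence $S$ is real analytic on $(2m_*,\infty)\setminus\fT$, it continues meromorphically to $\mathcal V\cap\cO_\alpha$, and all its poles there are resonances.
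\end{theorem}

We stress that $\lambda_0$ does not depend on the energy. The next statement shows that such poles occur. It is the relativistic analogue of the formula in \cite{BDFH}, with a heavy particle in the role of the excited atom.

\begin{corollary}[Breit-Wigner formula]\label{c:bw}
Let $n=2$, $m_1=1$ and $\cP=\frac12\phi_1^2\phi_2+\phi_1^4+\phi_2^4$. Let $m_2>2$ not be an integer. There is a disc around $m_2$ which, for all small $\lambda>0$, contains exactly one resonance $M_\lambda$. It is a pole of $S$, and, uniformly for real $z$ in the disc,
\[
S(z)=\frac{z-\overline{M_\lambda}}{z-M_\lambda}+O(\lambda),\qquad
\Im M_\lambda=-\frac{\lambda^2}{8m_2^2\sqrt{m_2^2-4}}+O(\lambda^3).
\]
\end{corollary}

We do not claim that every resonance is a pole of $S$, since a resonance need not couple to the two-particle channel. Nor do we determine the singularities at thresholds, or continue amplitudes with more than four legs.

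The proof has three steps. Proposition \ref{p:A} provides the dilated transfer operator. Proposition \ref{p:sector} confines its spectrum to a sector. Section \ref{s:proof} shows that the spectrum meets the physical edge of this sector only at masses and thresholds, and expresses the physical quantities through the dilated resolvent.

\begin{remark}
The letters $C,c$ denote positive constants which may vary from line to line.
\end{remark}

\section{Technical ingredients}\label{s:tech}

\subsection{The dilated transfer operator}

For real $\theta$, let $\langle\cdot\rangle_\theta$ be the theory with masses $e^\theta m_i$ and coupling $e^{2\theta}\lambda$. A change of variables gives
\begin{equation}\label{scal}
\langle F\rangle_\theta=\langle F^\theta\rangle_0 .
\end{equation}

Divide the line into cells of length $\ell$, indexed by $\Z$. Let $\fh=\C1\oplus\fh'$ be the $L^2$ space of $\R^n$-valued white noise on one cell. For finite $X\subset\Z$ put $\fh_X=\bigotimes_{j\in X}\fh'$, and set
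\[
\fH=\bigoplus_{X\neq\emptyset}\fh_X,\qquad \|u\|_1=\sum_X\|u_X\| .
\]
We write $U$ for the shift by one cell and $(\cdot,\cdot)$ for the bilinear pairing, with transpose $A^t$. The number of sites in the smallest interval containing $X$ is $d(X)$.

We define a commutative product by $u_X\cdot v_Y=u_X\otimes v_Y$ if $X\cap Y=\emptyset$, and $u_X\cdot v_Y=0$ otherwise. Hilbert-Schmidt kernels $g_{X,Y}:\fh_Y\to\fh_X$ are multiplied by the same rule in both indices. The symbol $\exp$ refers to this product, and kernels are measured in the Hilbert-Schmidt norm.

\begin{proposition}[Transfer operator]\label{p:A}
For small $\epsilon>0$ there are $\ell,\alpha_0,\lambda_0>0$ such that, for complex $|\theta|\le3\alpha_0$ and $0\le\lambda\le\lambda_0$, there are bounded operators $A(y)$, $\tau\ge\ell$, on $\C1\oplus\fH$ with the following properties.
\begin{enumerate}
\item[(i)] $A(y)A(y')=A(y+y')$ and $A(\tau,x+\ell)=UA(\tau,x)$. The family is jointly norm continuous, holomorphic in $\theta$, smooth in $\lambda$, and real for real $\theta$.
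\item[(ii)] For $y\in[\ell,2\ell]\times[0,\ell]$,
\[
A(y)=\exp\sum_{X,Y\ne\emptyset}g_{X,Y},\qquad \|g_{X,Y}\|\le\epsilon^{d(X\cup Y)} .
\]
\item[(iii)] Let $F$ be as in \eqref{F}, but with bounded test functions of compact support in the strip $0\le\tau\le\ell$, or let $F=\int h(x)\phi_1(\ell/2,x)dx$ with $h\in C_c^\infty$. There is an operator $A_F=\gamma\cdot A(\ell,0)$, holomorphic in $\theta$ and smooth in $\lambda$, with
\[
\sum_{X,Y}100^{d(X\cup Y\cup\{0\})}\|\gamma_{X,Y}\|<\infty .
\]
For real $\theta$, the expectation of such functions placed in successive strips with gaps $y_1,y_2,\dots$ is $(1,A_{F_0}A(y_1)A_{F_1}A(y_2)\cdots1)$. The factor $A(y_i)$ is omitted for adjacent strips.
\item[(iv)] Cutting test functions into strips therefore gives, for $F,F'\in\fF$, vectors $\eta_F,\zeta_{F'}\in\fH$ such that for real $\theta$
\begin{equation}\label{corr}
\langle\Theta F;F'_y\rangle_\theta=(\eta_F,A(y)\zeta_{F'}).
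\end{equation}
For every $\theta$, the $\zeta_F$ are dense for $\|\cdot\|_1$. In this norm $\zeta_{F^s}$ is continuous in $s$ and bounded by $Ce^{C|s|}$, uniformly in $\theta$. The same holds for the $\eta_F$.
\end{enumerate}
\end{proposition}

The proof is given in Section \ref{s:constr} and in the Appendix.

By (ii), $A(y)$ fixes $1$ and preserves $\fH$. Its block $A_{X,Y}$ is a sum of products $\bigotimes_ig_{X_i,Y_i}$ over all partitions of $(X,Y)$ into pairs of nonempty sets. For such a term put $D=\sum_id(X_i\cup Y_i)$. Then $|X|,|Y|\le D$, and the Hausdorff distance of $X$ and $Y$ is at most $D$. For fixed $Y$ and small $\epsilon$,
\begin{equation}\label{schur}
\sum_X\sum_{\text{partitions}}100^D\prod_i\|g_{X_i,Y_i}\|
\le\epsilon^{|Y|/2}\prod_{j\in Y}\Big(1+\sum_{X',\,Y'\ni j}(100\epsilon^{1/2})^{d(X'\cup Y')}\Big)\le\tfrac12 .
\end{equation}
The same holds with $X$ and $Y$ exchanged. We refer to the resulting operator bounds as the Schur test. In particular $\|A(y)|_\fH\|\le1/2$, also for the norm $\|\cdot\|_1$. From now on $A(y)$ acts on $\fH$.

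Put $\rho(X)=\max_{j\in X}|j|$. We call $u$ \emph{localized} if $4^{|X|}e^{\kappa\rho(X)}u\in\fH$ for some $\kappa\in(0,\frac12]$. By the Schur test, $A(y)$ and $A_F$ are bounded for these weighted norms.

\begin{lemma}[Cluster properties]\label{l:cl}
Let $u,v,u',v'$ be localized and $0\le x\le\ell$. For some $\kappa'>0$,
\begin{align}
\big\|e^{\kappa'\rho}\big[A(y)(U^ju\cdot v)-A(y)U^ju\cdot A(y)v\big]\big\|&\le C^\tau e^{-\kappa'|j|},\label{cl1}\\
\big\|e^{\kappa'\rho}\big[A_FU^ju-A(\ell,0)U^ju\cdot A_F1\big]\big\|&\le Ce^{-\kappa'|j|}.\label{cl2}
\end{align}
Moreover, up to an error $O(e^{-\kappa'(|i|+|j|+|j'|)})$,
\begin{equation}\label{cl3}
(U^{j'}u'\cdot U^iv',U^ju\cdot v)=(U^{j'}u',U^ju)(U^iv',v)+(U^{j'}u',v)(U^iv',U^ju).
\end{equation}
\end{lemma}

\begin{proof}
By the Cauchy-Schwarz inequality, $\|u\cdot v\|\le\|2^{|X|/2}u\|\,\|2^{|X|/2}v\|$. Take $\kappa'$ much smaller than $\kappa$. We may then restrict $u$ and $v$ to $\rho\le|j|/3$ with an admissible error.

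Let $\tau\le2\ell$. The terms that do not cancel in \eqref{cl1} contain a pair $(X_i,Y_i)$ connecting the two supports, or two overlapping pairs attached to different supports. They have $D\ge|j|/3$, so \eqref{schur} gives the bound. For larger $\tau$, telescope using the semigroup law.

In \eqref{cl2} only the $\gamma_{X,Y}$ with $Y\ne\emptyset$ contribute, and $Y$ must lie in the support of $U^ju$. Now use Proposition \ref{p:A} (iii).

For \eqref{cl3}, cut at the largest gap between the points $0,i,j,j'$, and restrict all four vectors to a radius smaller than half of this gap. Both sides then factorize across the gap. Since the vectors are orthogonal to $1$, the two sides agree.
\end{proof}

\subsection{Spectrum of the dilated transfer operator}

Let $\fH_0$ be the sum of the $\fh_X$ with $\min X=0$. Write $u=\sum_jU^ju_j$ with $u_j\in\fH_0$, and put $\hat u(p)=\sum_je^{-ij\ell p}u_j$. Let $\hat A(y;p)$ be the corresponding fiber of $A(y)$. It sees the momentum only modulo $2\pi/\ell$. We select the exact momentum $p$ by
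\[
A_p(\tau)=\frac1\ell\int_0^\ell e^{ipx}\hat A(\tau,x;p)\,dx .
\]
The integrand is periodic in $x$. Hence
\begin{equation}\label{semi}
\hat A(\tau,x;p)A_p(\tau')=e^{-ipx}A_p(\tau+\tau'),\qquad A_p(\tau)A_p(\tau')=A_p(\tau+\tau').
\end{equation}
By the Schur test, $A_p(\tau)$ is holomorphic for $\ell|\Im p|<1$, and $4^{|X|}A_p(\tau)$ is bounded. Both statements survive conjugation with $e^{\kappa\rho}$.

The semigroup is defined only for $\tau\ge\ell$, so we need a substitute for $H-z$. Let $b$ be the derivative of Dickman's function and $\varpi$ Buchstab's function. For $\Re s>0$ they satisfy \cite[Chapters III.5, III.6]{Te}
\[
1+\int_1^\infty b(t)e^{-st}dt=\exp\Big(-\int_1^\infty\frac{e^{-st}}t\,dt\Big)=\Big(1+\int_1^\infty\varpi(t)e^{-st}dt\Big)^{-1}.
\]
Furthermore $\int b=-1$, and for some constant $c_0>0$ both $b$ and $\varpi-c_0$ decay faster than any exponential. Define
\begin{equation}\label{ZR}
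\cZ(z,p)=1+\int_1^\infty b(t)e^{\ell tz}A_p(\ell t)\,dt,\qquad
R(z,p)=\int_\ell^\infty e^{\tau z}A_p(\tau)\,d\tau .
\end{equation}
The operator $\cZ$ is entire in $z$, while $R$ is at first defined in a left half-plane. The scalar identities are convolution identities, so by \eqref{semi} they carry over:
\begin{equation}\label{ids}
R=-\cZ^{-1}\partial_z\cZ,\qquad \cZ^{-1}=\frac{c_0}\ell R+\text{entire},\qquad
(1-e^{\tau z}A_p(\tau))R=\text{entire}.
\end{equation}
The first identity continues $R$ wherever $\cZ^{-1}$ continues.

\begin{definition}
The spectrum $\sigma=\sigma^\theta$ is the set of $(E,p)\in\C\times\R$ for which there are unit vectors $u_k\in\fH$ with $(A(y)-e^{-\tau E-ixp})u_k\to0$ for all $y$. Such a point is called discrete if $E$ can be joined to the left half-plane by a path on which $\cZ(\cdot,p)$ is upper semi-Fredholm, that is, has closed range and finite dimensional kernel.
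\end{definition}

On $\sigma$ we have $\Re E\ge c>0$ and
\[
|e^{-\tau E-ixp}-e^{-\tau'E-ix'p}|\le\|A(y)-A(y')\| .
\]
Norm continuity therefore implies that
\begin{equation}\label{cpt}
\{(\lambda,\theta,E,p):(E,p)\in\sigma^\theta,\ \Re E\le E_0\}\quad\text{is compact for every }E_0 .
\end{equation}

\begin{lemma}[HVZ theorem]\label{l:hvz}
Let $p$ be real.
\begin{enumerate}
\item[(i)] $(z,p)\in\sigma$ if and only if $\cZ(z,p)$ is not bounded below.
\item[(ii)] $\sigma+\sigma\subset\sigma$.
\item[(iii)] If $(z,p)\notin\sigma+\sigma$, then $\cZ(z,p)$ is upper semi-Fredholm.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Let $\cZ u_k\to0$ with $\|u_k\|=1$. By \eqref{ids}, $1-e^{\tau z}A_p(\tau)$ is a bounded multiple of $\cZ$. With \eqref{semi} we obtain
\begin{equation}\label{weyl}
(\hat A(y;p)-e^{-\tau z-ixp})u_k\to0\quad\text{for all }y .
\end{equation}
Narrow wave packets around $p$ then show that $(z,p)\in\sigma$.

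Conversely, a sequence as in the definition of $\sigma$ satisfies $(U-e^{-i\ell p})u_k\to0$, so it concentrates at the fiber $p$. Since $\int b=-1$, it is asymptotically annihilated by
\[
1+\ell^{-1}\int_1^\infty\!\!\int_0^\ell b(t)e^{\ell tz+ipx}A(\ell t,x)\,dx\,dt .
\]
The fibers of this operator are norm continuous, and the one at $p$ is $\cZ(z,p)$.

(ii) Take finitely supported approximate eigenvectors $u,v$ for the two points. By \eqref{cl1} and \eqref{cl3}, $U^ju\cdot v$ is an approximate eigenvector for their sum when $j$ is large.

(iii) Suppose that $\cZ$ is not upper semi-Fredholm. Then \eqref{weyl} holds for unit vectors $u_k$ tending weakly to zero. Replace $u_k$ by $e^{\ell z}A_p(\ell)u_k$. Then $4^{|X|}u_k$ is bounded, and \eqref{weyl} holds with the weight $4^{|X|}$. The operator $1_{d(X)\le d_0}A_p(\ell)$ is compact for every $d_0$. Thus $u_k$ concentrates on sets of bounded cardinality and diverging diameter. Such sets contain a diverging gap.

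For $r\ge1$ put $\chi(X_1,X_2)=\min\{1,(\min X_2-\max X_1)_+/r\}$, and define $J_r$ from $\fH$ to $\fH\otimes\fH$ by
\[
(J_ru)_{X_1,X_2}=\chi(X_1,X_2)\,u_{X_1\cup X_2}.
\]
On $\fh_X$ this map multiplies the norm by at most $|X|^{1/2}$, and by at least $1$ if $X$ has a gap of length $r$. Different $X$ have orthogonal images. We claim that, for $y\in[\ell,2\ell]\times[0,\ell]$,
\begin{equation}\label{inter}
\|J_rA(y)-(A(y)\otimes A(y))J_r\|\le C/r .
\end{equation}

Consider the block from $Y$ to $(X_1,X_2)$. A partition in which no pair meets both $X_1$ and $X_2$ determines a decomposition $Y=Y_1\cup Y_2$. It occurs in both terms of \eqref{inter}, with weights $\chi(X_1,X_2)$ and $\chi(Y_1,Y_2)$, and these differ by at most $2D/r$. This includes overlapping $X_1,X_2$, for which the first weight is zero. Every other partition occurs only in the first term, with weight at most $D/r$. There are at most $2^D$ ways of splitting a given term, so \eqref{schur} proves \eqref{inter}.

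The map $J_r$ intertwines $U$ and $U\otimes U$, and the same estimates hold in each fiber. Let $r=r_k\to\infty$ slowly. Then $J_ru_k$ has norm at least $1-o(1)$, and wave packets show that $e^{-\tau z-ixp}$ is a joint approximate eigenvalue of the operators $A(y)\otimes A(y)$.

A joint approximate eigenvalue of a commuting family extends to one of any larger commuting family \cite{SlZ}. We apply this to the operators $A(y)\otimes1$ and $1\otimes A(y)$. It gives $e^{-\tau z-ixp}=\chi_1(y)\chi_2(y)$, where each $\chi_i$ is a joint approximate eigenvalue of the $A(y)$. Each $\chi_i$ is continuous, multiplicative, nonzero and bounded in $x$. Therefore $\chi_i=e^{-\tau E_i-ixp_i}$ with $p_i$ real, and $(z,p)\in\sigma+\sigma$.
\end{proof}

The index is constant along a path of semi-Fredholm operators, and $\cZ$ is invertible in the left half-plane. By the analytic Fredholm theorem, $R(\cdot,p)$ is therefore meromorphic near a discrete point, with a principal part of finite rank. By \eqref{ids} it does have a pole there. Put
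\begin{equation}\label{G}
G_{F,F'}(z,p,\theta)=\frac\ell{2\pi}\big(\hat\eta_F(-p),R(z,p)\hat\zeta_{F'}(p)\big)
=\frac1{2\pi}\int_{\tau\ge\ell}e^{\tau z+ipx}(\eta_F,A(y)\zeta_{F'})\,dy .
\end{equation}
By the density in Proposition \ref{p:A} (iv), these functions detect the order and the rank of every pole of $R$. For $\theta=0$ and real $p$, \eqref{corr} gives
\begin{equation}\label{G0}
G_{\bar F,F'}(z,p,0)=\big\langle\psi_F(p),e^{\ell(z-H_p)}(H_p-z)^{-1}\psi_{F'}(p)\big\rangle .
\end{equation}

\begin{lemma}[Complex mass shells]\label{l:shell}
Let $(E,p_0)$ be a discrete point of $\sigma^{\theta_0}$, where $|\theta_0|<3\alpha_0$. For complex $(z,p,\theta)$ near $(E,p_0,\theta_0)$, the operator $\cZ$ fails to be invertible exactly when
\[
e^{-2\theta}(z^2-p^2)=e^{-2\theta_0}(E^2-p_0^2).
\]
\end{lemma}

\begin{proof}
The class $\fF$ is invariant under the generators of rotations and dilations. For real $\theta$, differentiate the rotation invariance of \eqref{corr} and the scaling law \eqref{scal}, and integrate by parts in \eqref{G}. The boundary terms at $\tau=\ell$ are entire in $z$. We find that each of the vector fields
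\[
p\,\partial_z+z\,\partial_p,\qquad \partial_\theta+z\,\partial_z+p\,\partial_p
\]
maps $G_{F,F'}$ to a finite linear combination of functions of the same kind, plus a function that is entire in $z$. These identities extend to complex $\theta$, and then along a path to a neighborhood of $(E,p_0,\theta_0)$.

By a finite dimensional reduction, the set where $\cZ$ is not invertible is locally the zero set of a Weierstrass polynomial in $z$. Near a generic point with $p$ real, each irreducible component is a graph $z=E(p,\theta)$. Let $k\ge1$ be the order of the pole of $R$ along this graph. Some $G_{F,F'}$ has a pole of order exactly $k$ there. A vector field that is not tangent to the graph would raise the order to $k+1$, which the identities exclude. So both fields are tangent, and $e^{-2\theta}(z^2-p^2)$ is constant on the component. Every component passes through $(E,p_0,\theta_0)$, and this fixes the constant.
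\end{proof}

\begin{proposition}[Location of the spectrum]\label{p:sector}
Let $0\le\alpha\le\alpha_0$. Every $(E,p)\in\sigma^{i\alpha}$ satisfies $0\le\arg E\le\alpha$. If $\arg E=\alpha>0$, then $(E,p)$ is a finite sum of discrete points with argument $\alpha$ and momentum zero.
\end{proposition}

\begin{proof}
For $|\alpha|\le2\alpha_0$ let
\[
\varphi(\alpha,E_0)=\max\{\arg E:(E,p)\in\sigma^{i\alpha},\ \Re E\le E_0\},
\]
with value $-\infty$ if the set is empty. By \eqref{cpt}, $\varphi$ is upper semicontinuous and smaller than $\pi/2$.

Suppose that $\varphi>0$, and choose a maximizer $(E,p)$ with minimal real part. It is not in $\sigma+\sigma$, because both summands would be maximizers with smaller real part. The set of $z$ with $\Re z\le E_0$ and $\arg z>\varphi$ contains no spectrum, and it connects $E$ to the left half-plane. By Lemma \ref{l:hvz}, the point is discrete.

By Lemma \ref{l:shell}, $\sigma$ contains the points $((E^2-p^2+p'^2)^{1/2},p')$ for $p'$ near $p$. Decreasing $|p'|$ lowers the real part and raises the argument. Hence $p=0$. The same lemma now gives
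\begin{equation}\label{rot}
(e^{it}E,0)\in\sigma^{i(\alpha+t)}\qquad\text{for small real }t .
\end{equation}

For $\alpha=0$, the point $E$ would be a non-real pole of one of the functions \eqref{G0}. This is impossible, so
\begin{equation}\label{zero}
\varphi(0,E_0)\le0\qquad\text{for all }E_0 .
\end{equation}

For $t>0$ the rotation \eqref{rot} lowers the real part. Together with upper semicontinuity, a continuity argument in $\alpha'$ yields
\[
\varphi(\alpha,E_0)>0\ \Longrightarrow\ \varphi(\alpha',E_0)\ge\varphi(\alpha,E_0)+\alpha'-\alpha
\qquad(\alpha\le\alpha'\le2\alpha_0).
\]
Taking $\alpha'=0$ shows that $\varphi\le0$ for $\alpha\le0$. Taking $\alpha'=2\alpha_0$ shows that $\varphi\le\pi/2-\alpha_0$ for $\alpha\le\alpha_0$.

For $t<0$ and $\alpha\le\alpha_0$, the rotation therefore increases $\log\Re E$ at a rate less than $k=1+\cot\alpha_0$. If $\varphi(\alpha,E_0)>\alpha>0$, the same continuity argument gives
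\[
\varphi\big(\alpha',E_0e^{k(\alpha-\alpha')}\big)\ge\varphi(\alpha,E_0)-(\alpha-\alpha')\qquad(0\le\alpha'\le\alpha).
\]
At $\alpha'=0$ this contradicts \eqref{zero}. Thus $\arg E\le\alpha$. The lower bound follows from $\varphi(-\alpha,\cdot)\le0$, since $(E,p)\mapsto(\bar E,-p)$ maps $\sigma^{i\alpha}$ onto $\sigma^{-i\alpha}$.

Finally, let $\arg E=\alpha>0$. If the point is not in $\sigma+\sigma$, it is discrete, and $p=0$ as above. Otherwise both summands have argument $\alpha$, and we repeat the argument for each of them. The process stops because $\Re E\ge c$ on $\sigma$.
\end{proof}

\section{Proof of the main result}\label{s:proof}

\begin{proof}[Proof of Theorem \ref{t:res}]
Let
\[
\Sigma=\{z:(e^{i\alpha}z,0)\in\sigma^{i\alpha}+\sigma^{i\alpha}\}.
\]
This is a closed subset of the sector $-\alpha\le\arg z\le0$. Let $\cO_\alpha$ be the component of $\C\setminus\Sigma$ that contains the upper half-plane. It contains $\R\setminus\Sigma$. By Lemma \ref{l:hvz}, $R(e^{i\alpha}z,0)$ is meromorphic on $\cO_\alpha$, with principal parts of finite rank. Let $\mathcal R_\alpha$ be its set of poles.

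The vectors
\[
\eta(\theta)=\int e^{-(s+\theta)^2}\eta_{\bar F^s}\,ds,\qquad
\zeta(\theta)=\int e^{-(s+\theta)^2}\zeta_{F'^s}\,ds
\]
are holomorphic in $\theta$ for the norm $\|\cdot\|_1$. For real $\theta$ and $\tau\ge\ell$, \eqref{scal} and \eqref{corr} give, at momentum zero,
\[
\frac\ell{2\pi}\big(\widehat{\eta(\theta)},A_0(\tau)\widehat{\zeta(\theta)}\big)=e^{-\theta}\langle\xi_F,e^{-e^\theta\tau M}\xi_{F'}\rangle .
\]
Both sides are holomorphic in $\theta$. We put $\theta=i\alpha$ and integrate against $e^{e^\theta z\tau}$ over $\tau\ge\ell$. This yields
\begin{equation}\label{cont}
\frac{\ell e^{2\theta}}{2\pi}\big(\widehat{\eta(\theta)},R(e^\theta z,0)\widehat{\zeta(\theta)}\big)
=\big\langle\xi_F,e^{\ell e^\theta(z-M)}(M-z)^{-1}\xi_{F'}\big\rangle .
\end{equation}
The right side differs from $\langle\xi_F,(M-z)^{-1}\xi_{F'}\rangle$ by an entire function. This proves the continuation.

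Suppose that a bounded functional annihilates all vectors $\zeta(\theta)$. Its value on $\zeta_{F^s}$ is a continuous, exponentially bounded function of $s$. Replacing $F$ by its dilates, we see that the convolution of this function with a Gaussian vanishes. So the function vanishes, and the functional is zero. Thus the vectors $\zeta(\theta)$ are dense. The same argument applies to the $\eta(\theta)$ and to the $\xi_F$. Hence every pole of $R$ appears in \eqref{cont}, and (ii) holds with $\Sigma\cap\R$ in place of $\fT$.

By Stone's formula, $M$ has no singular continuous spectrum outside $\Sigma$. Since $\|(M-z)^{-1}\|\le1/\Im z$, the real poles are simple and their residues are given by the eigenprojections of $M$. So the real points of $\mathcal R_\alpha$ are the eigenvalues outside $\Sigma$, and these have finite multiplicity.

By the last part of Proposition \ref{p:sector}, every point of $\Sigma\cap\R$ is a sum of at least two numbers $M_j>0$ such that $(e^{i\alpha}M_j,0)$ is discrete. By \eqref{cont} each $M_j$ is an eigenvalue. Hence $\Sigma\cap\R\subset\fT$. Conversely, every eigenvalue $M_j$ lies in $\mathcal R_\alpha\cup\Sigma$, so $(e^{i\alpha}M_j,0)\in\sigma$. Lemma \ref{l:hvz} (ii) then gives $\fT\subset\Sigma$. Thus $\fT=\Sigma\cap\R$ is closed. It is countable because $\mathfrak k$ is separable. This proves (i)--(iii).

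For (iv), let $d\varrho$ be the K\"all\'en-Lehmann measure of $\phi_i$, and take $F=F'=\phi_i(f)$. At momentum zero the spectral measure of $\psi_{F^\theta}$ is
\[
\tilde f(e^\theta M)^2\,\frac{d\varrho(M)}{4\pi M},\qquad \tilde f(M)=\int f(y)e^{-\tau M}dy .
\]
This is holomorphic in $\theta$, so \eqref{cont} holds without Gaussian averaging. Up to an entire function, its right side is
\[
\tilde f(e^\theta z)^2\int\frac{d\varrho(M)}{4\pi M(M-z)} .
\]
We can choose $f$ so that the prefactor is nonzero at any given point. Since $2M(M^2-z^2)^{-1}=(M-z)^{-1}+(M+z)^{-1}$, the propagator continues as stated.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:scat}]
Put $k(z)=(z^2/4-m_*^2)^{1/2}$. In this proof
\[
\omega(p)=(p^2+e^{2\theta}m_*^2)^{1/2},\quad \mathbf p=(p',p,q),\quad E=\omega(p)+\omega(q-p),\quad E'=\omega(p')+\omega(q-p').
\]
We work in a small complex neighborhood of the compact set
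\[
z\in I,\qquad p=p'=k(z),\qquad q=0,\qquad \theta=0 .
\]
We also let $z$ run along fixed paths that join these points to the left half-plane through the upper or the lower half-plane.

\emph{Step 1: one-particle states.} Let $\theta=0$. All energies in $\sigma$ are real, and all points of $\sigma$ are sums of discrete points. By \eqref{G0}, the discrete points lie on mass shells of the physical theory. Hence the only spectrum at or slightly above $\omega(p)$, and the only spectrum below it, is a simple pole of $R(\cdot,p)$ of rank one at $\omega(p)$. By Lemma \ref{l:shell} and the operator Rouch\'e theorem \cite{GS}, this persists for small complex changes of $p$ and $\theta$. Put
\[
\cZ_p=\cZ(z-\omega(p),q-p).
\]
Then $(E-z)\cZ_p^{-1}$ is holomorphic in our domain. Conjugation with $e^{\kappa\rho}$ changes $\cZ$ by $O(\kappa)$. By Cauchy's formula, $(E-z)\cZ_p^{-1}$ therefore preserves localized vectors, with a uniform $\kappa>0$.

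Let $\varphi=\phi_1-\langle\phi_1\rangle$ and $B=A_F$ with $F=\int h(x)\varphi(\ell/2,x)dx$. We choose $h$ so that its Fourier transform does not vanish at the momenta considered. Then $B1\in\fH$. Let $u_p$ be minus the residue of $R(z,p)\widehat{B1}(p)$ at $z=\omega(p)$. It is localized and holomorphic, and
\[
\hat A(y;p)u_p=e^{-\tau\omega(p)-ixp}u_p .
\]
We define $u'_{p'}$ in the same way from the transposed operators.

\emph{Step 2: the four-point kernel.} For real $p$ and $q$ consider
\[
\Xi=\sum_je^{ij\ell p}(BU^ju_p)^\wedge(q),\qquad J_pv=\sum_je^{ij\ell p}(U^ju_p\cdot v)^\wedge(q).
\]
These are distributions in $p$ with values in $\fH_0$; components along $1$ are discarded. By \eqref{cl1} and \eqref{cl2},
\[
\cZ(z,q)J_p=J_p\cZ_p+V,\qquad \Xi=J_pv_0+r_0,\qquad -\partial_z\cZ(z,q)\,\Xi=J_pv+r .
\]
Here $v_0$ and $v$ are localized. The vectors $r_0$, $r$, and $Vv$ for any localized $v$, are given by exponentially convergent series. They are square summable with the weight $e^{\kappa'\rho}$ and holomorphic in our complex domain. The factor $C^\tau$ in \eqref{cl1} is absorbed by the decay of $b$. Define $\Xi',J'_{p'},V',v_0',r_0'$ analogously from the transposed operators, and put
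\[
w_1=r-V\cZ_p^{-1}v,\qquad w_1'=r_0'-V'(\cZ_{p'}^t)^{-1}v_0' .
\]
Using $R=-\cZ^{-1}\partial_z\cZ$ we obtain
\begin{equation}\label{four}
(\Xi',R(z,q)\Xi)=(\Xi',J_p\cZ_p^{-1}v)+\big(J'_{p'}(\cZ^t_{p'})^{-1}v_0',w_1\big)+\big(w_1',\cZ(z,q)^{-1}w_1\big).
\end{equation}

By \eqref{cl3}, the first term is the sum of a direct term proportional to $\delta(p-p')$, an exchange term, and an exponentially convergent series. The exchange term is supported where $p+p'-q\in\frac{2\pi}\ell\Z$. Let $\mathcal G_\theta(z;\mathbf p)$ be \eqref{four} without the direct and exchange terms. Then
\begin{equation}\label{M}
\mathcal M_\theta:=(E-z)(E'-z)\,\mathcal G_\theta=\text{holomorphic}+\big((E'-z)w_1',\,\cZ(z,q)^{-1}(E-z)w_1\big),
\end{equation}
and both vectors in the last pairing are holomorphic. In a left half-plane we have
\[
\mathcal G_\theta=\int_{2\ell}^\infty e^{(\tau-\ell)z}\mathcal K_\theta(\tau;\mathbf p)\,d\tau .
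\]
Here $\mathcal K_\theta(\tau)$ is $(\Xi',A_q(\tau-\ell)\Xi)$ without its direct and exchange terms. It is holomorphic in $(\theta,\mathbf p)$ and bounded by $C^\tau$.

\emph{Step 3: scaling.} Let $\theta$ be real, and write the one-particle part of $\varphi(0)\Omega$ as $\int|p\rangle dp$. Then $\langle p'|p\rangle=N(p)\delta(p-p')$, where $N=Z/4\pi\omega$ with a constant $Z>0$.

By Proposition \ref{p:A} (iii), $(1,BA(y_1)BA(y)BA(y_2)B1)$ is the physical four-point function. Integrate it against wave packets in $x_1,x_2$, take Laplace transforms in $\tau_1,\tau_2$, and integrate around the one-particle poles. This shows that, for $\tau\ge2\ell$,
\begin{equation}\label{phys}
\frac1{2\pi}\int e^{iqx}\,\langle p'|\varphi(0)\,e^{-\tau H-ixP}1_{\Omega^\perp}\,\varphi(0)|p\rangle\,dx
\end{equation}
equals $(\Xi',A_q(\tau-\ell)\Xi)$ times a nonvanishing holomorphic factor. This factor consists of constants, values of $\hat h$ and exponentials of $\ell\omega$. We include it in $\mathcal K_\theta$, and we include it together with $e^{\ell z}$ in $\mathcal G_\theta$ and $\mathcal M_\theta$.

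The scaling law gives $\mathcal K_0(e^\theta\tau;\mathbf p)=e^{3\theta}\mathcal K_\theta(\tau;e^\theta\mathbf p)$ for $\theta\ge0$. Hence
\begin{equation}\label{Gscal}
\mathcal G_0(z;\mathbf p)=e^{4\theta}\mathcal G_\theta(e^\theta z;e^\theta\mathbf p)+2\ell\int_0^\theta e^{4s+2\ell e^sz}\,\mathcal K_s(2\ell;e^s\mathbf p)\,ds .
\end{equation}
This extends to complex $\theta$, and the last term is entire in $z$.

Fix $z_0\in I$ that is neither a threshold nor an eigenvalue, and such that $2k(z_0)\notin\frac{2\pi}\ell\Z$. Then there is no exchange term near $\mathbf p_0=(k(z_0),k(z_0),0)$. Take $\theta=i\alpha$. The operator $\cZ(e^\theta z,e^\theta q)$ is invertible on a path to $z_0$ through the upper half-plane, first for $q=0$ and hence for small $q$. By \eqref{M} and \eqref{Gscal}, $\mathcal M_0$ continues from above to a holomorphic function $\mathcal M_+$ near $(z_0;\mathbf p_0)$. With $\theta=-i\alpha$ we obtain a continuation $\mathcal M_-$ from below.

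The direct term in the Laplace transform of \eqref{phys} is
\[
\delta(p-p')\Big[\frac{N(p)N(q-p)}{E-z}+\text{holomorphic}\Big].
\]

\emph{Step 4: reduction formula.} Let $\theta=0$. Let $f_1,f_2$ be smooth and supported close to $k(z_0)$ and $-k(z_0)$, and put $\psi_i=\int f_i(p)|p\rangle dp$. Let $g\in C_c^\infty(\R)$ have small support and equal $1$ near $z_0$. Set
\[
\Phi_t=g(H)e^{itH}\varphi(h_t)e^{-itH}\psi_1,\qquad \hat h_t=e^{-it\omega}f_2 .
\]
The factor $g(H)$ and the support of $f_1$ restrict the energy transfer of $\varphi(h_t)$ to a neighborhood of the isolated mass shell. So $\Phi_t$ is $g(H)$ applied to a Haag-Ruelle approximant, and $\Phi_t\to\psi_1\times^\pm\psi_2$ as $t\to\pm\infty$.

Define $\Phi'_t$ from $f_1',f_2'$ in the same way. The jump across the real axis of the Laplace transform of \eqref{phys} is $2\pi i$ times the spectral density of $H$. By Stone's formula, $\langle\Phi'_t,\Phi_{-t}\rangle$ is the integral over $p,p',q$ of $\overline{f_1'(p')f_2'(q-p')}f_1(p)f_2(q-p)$ against
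\[
N(p)N(q-p)\delta(p-p')+\sum_\pm\frac{\pm1}{2\pi i}\int\frac{g(z)^2e^{it(E+E'-2z)}\mathcal M_\pm(z;\mathbf p)}{(E-z\mp i0)(E'-z\mp i0)}\,dz .
\]
Since $\partial_pE\ne0$, we may use $E$ and $E'$ as variables. As $t\to\infty$,
\[
\frac{e^{its}}{s-i0}\to2\pi i\,\delta(s),\qquad \frac{e^{its}}{s+i0}\to0 .
\]
The sum over $\pm$ therefore tends to $2\pi i\,\delta(E-E')\mathcal M_+(E;\mathbf p)$. We compare with \eqref{Sdef} at $q=0$ and use \eqref{Gscal}. With $k=k(z)$ and $\theta=i\alpha$, we obtain for $z$ near $z_0$
\begin{equation}\label{Sfinal}
S(z)=1+\frac{\pi i\,z}{2kN(k)^2}\,e^{2\theta}\mathcal M_\theta\big(e^\theta z;e^\theta k,e^\theta k,0\big).
\end{equation}
Only countably many $z_0$ were excluded. By \eqref{M} and \eqref{ids}, this is \eqref{Sform}. Real poles are impossible because $|S|\le1$. All neighborhoods were chosen by compactness, so they are locally uniform in $\lambda$.
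\end{proof}

\begin{proof}[Proof of Corollary \ref{c:bw}]
Fix an interval $I$ around $m_2$, and fix $\alpha$ as in Theorem \ref{t:scat} for $\lambda$ near $0$. For $\lambda=0$, the number $m_2$ is a simple eigenvalue of $M$ and not a threshold. Choose a small closed disc around it in $\mathcal V\cap\cO_\alpha$ that contains no other pole. By \eqref{cpt} and the operator Rouch\'e theorem, for small $\lambda$ the disc still lies in $\cO_\alpha$, and $R$ has exactly one pole $M_\lambda$ in it. This pole is simple.

On the boundary circle, $\cZ$ is invertible uniformly down to $\lambda=0$. So $S$ and the propagator $\Delta$ of $\phi_2$ are smooth in $\lambda$ there. The Taylor coefficients of the Schwinger functions at $\lambda=0$ are given by Feynman graphs \cite{Di}. The transforms, contour integrals and continuations used above commute with differentiation in $\lambda$. Thus, uniformly on the circle,
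\[
\Delta(z)=\frac1{m_2^2-z^2}+\frac{\lambda^2\Pi(z)}{(m_2^2-z^2)^2}+O(\lambda^3),\qquad
S(z)=1+\frac{i\mathcal A(z)}{2z\sqrt{z^2-4}}+O(\lambda^3).
\]
Here $\Pi$ is the second order self-energy, and $\mathcal A$ is the sum of the amputated on-shell graphs of order at most two.

Only the $\phi_1$ loop contributes to $\Im\Pi(m_2)$. It equals $\frac1{8\pi}\int_0^1(1-z^2t(1-t))^{-1}dt$, so
\[
\Im\Pi(m_2)=\frac1{4m_2\sqrt{m_2^2-4}} .
\]
Moreover
\[
M_\lambda^2=\oint z^2\Delta\,dz\Big/\oint\Delta\,dz=m_2^2-\lambda^2\Pi(m_2)+O(\lambda^3).
\]
This gives the stated value of $\Im M_\lambda$.

The only graph in $\mathcal A$ that is singular in the disc is $\lambda^2/(m_2^2-z^2)$. Integrating over the circle, we find that the residue of $S$ at $M_\lambda$ is $2i\Im M_\lambda+O(\lambda^3)$, which is nonzero. By the maximum principle, the regular part of $S$ is $1+O(\lambda)$ in the disc. Since $|z-M_\lambda|\ge c\lambda^2$ for real $z$, the formula follows.
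\end{proof}

\section{Construction of the dilated transfer operator}\label{s:constr}

We prove Proposition \ref{p:A}, except for the density statement, which is left to the Appendix. We first work on a circle of $N$ cells, where $d(X)$ refers to the shortest arc containing $X$. All bounds are uniform in $N$. The parameter $\epsilon$ is replaced finitely many times by a fixed positive power of itself.

\subsection{The transfer operator as a polymer operator}

Let $0<\delta\le1$, and choose reference masses $\mu_i=(1+\delta)^{-1/2}m_i$. Up to an additive constant, the Hamiltonian with parameter $\theta$ is the free Hamiltonian with masses $\mu_i$ plus $\int:\!\cP^\theta(\phi)\!:_\mu dx$, where
\[
\cP^\theta=\frac12\sum_i(e^{2\theta}m_i^2-\mu_i^2)\phi_i^2+\lambda e^{2\theta}\exp\Big(\frac{2\theta+\log(1+\delta)}{8\pi}\Delta_\phi\Big)\cP .
\]
We use this for complex $|\theta|\le3\alpha_0:=\delta/8$ and for $0\le\lambda\le\lambda_0\le\delta$. All coefficients are $O(\delta)$. The real part of the first sum is positive definite, and so is the real part of the leading form of the second term when $\lambda>0$.

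In this section $\omega=(\mu^2-\partial_x^2)^{1/2}$. Write the time-zero field as $(2\omega)^{-1/2}\xi$, with $\xi$ a white noise. The Fock space becomes $\fh^{\otimes N}$. Let $\sT(y)$ be $e^{-\tau H-ixP}$ for the above Hamiltonian, defined by the Feynman-Kac-Nelson formula. These operators form a commuting semigroup. For $y\in[\ell,2\ell]\times[0,\ell]$, the kernel of $\sT(y)$ with respect to two independent white noises $\xi,\xi'$ is, up to a constant,
\begin{equation}\label{kernel}
\mathbb E_\beta\prod_{j,k}e^{-Q_{jk}}\prod_j\Phi_j,\qquad \Phi_j=e^{-V_j}.
\end{equation}

The first product is Mehler's kernel. With $\mathsf c=e^{-\tau\omega-x\partial_x}$, its exponent is the Wick ordered form
\[
\sum_{j,k}Q_{jk}=\tfrac12\Big\langle\xi,\frac{|\mathsf c|^2}{1-|\mathsf c|^2}\xi\Big\rangle+\tfrac12\Big\langle\xi',\frac{|\mathsf c|^2}{1-|\mathsf c|^2}\xi'\Big\rangle-\Big\langle\xi,\frac{\mathsf c}{1-|\mathsf c|^2}\xi'\Big\rangle,
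\]
split according to pairs of cells. In the second product, $V_j$ is the integral of $:\!\cP^\theta(\phi)\!:_\mu$ over box $j$, that is, over $[0,\tau]$ times cell $j$. The field in the strip is
\[
\phi(s)=\frac{\sinh(\tau-s)\omega}{\sinh\tau\omega}\frac{\xi}{\sqrt{2\omega}}+\frac{\sinh s\omega}{\sinh\tau\omega}\frac{e^{-x\partial_x}\xi'}{\sqrt{2\omega}}+\big((\mu^2-\Delta_D)^{-1/2}\beta\big)(s).
\]
Here $\beta$ is a third white noise, on the strip, and $\Delta_D$ is the Dirichlet Laplacian. The restrictions of $(\xi,\xi',\beta)$ to different cells are independent.

\begin{definition}
Let $\Pi$ be the projection onto $1\in\fh$. A polymer operator of size $\epsilon$, with background $O\in\{\Pi,1\}$, is an operator of the form
\[
\sum_{\{X_1,\dots,X_k\}\ \mathrm{disjoint}}K(X_1)\otimes\dots\otimes K(X_k)\otimes\bigotimes_{j\notin\bigcup X_i}O,
\qquad \|K(X)\|_{HS}\le\epsilon^{d(X)} .
\]
\end{definition}

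Put $p_d=C_0d^3$ with a large constant $C_0$. Let $\mathbb E_{j,r}$ be the conditional expectation given the noises in the cells within distance $r$ of $j$, and let $\mathbb E_{j,-1}=0$. Define
\[
\tn\Psi_j=\sum_{r\ge0}\epsilon^{-(2r+1)}\big\|(\mathbb E_{j,r}-\mathbb E_{j,r-1})\Psi\big\|_{L^{p_{2r+1}}} .
\]

\begin{lemma}\label{l:poly}
For $\ell$ large and then $\delta$ small, $\tn{\Phi_j-1}_j\le1/2$. Whenever $\tn{\Phi_j-1}_j\le1$ for all $j$, the kernel \eqref{kernel} is a polymer operator of size $2\epsilon^{1/2}$ with background $\Pi$.
\end{lemma}

\begin{proof}
All symbols above are holomorphic in a strip whose width does not depend on $\ell$ or $\delta$. Away from the spatial diagonal, the kernels expressing $\phi$ through the noises thus decay exponentially, together with their first derivatives. Let $Y$ be an $L^2$ limit of polynomials of degree at most $k$ in the field in box $j$. Let $Y'$ arise from $Y$ by resampling the noises at distance greater than $r$. For linear $Y$, the kernel bounds give $\|Y-Y'\|_2\le C_\ell e^{-c\ell r}\|Y\|_2$. Second quantization and hypercontractivity then give
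\begin{equation}\label{resample}
\|Y\|_p\le C_kp^{k/2}\|Y\|_2,\qquad \|Y-Y'\|_p\le C_{k,\ell}\,p^{k/2}e^{-c\ell r}\|Y\|_2 .
\end{equation}

We also need Nelson's bound \cite{GJ}, with its dependence on $p$. With an ultraviolet cutoff $\Lambda$,
\[
\Re V_{j,\Lambda}\ge-C(\log\Lambda)^\nu,\qquad \|V_j-V_{j,\Lambda}\|_p\le Cp^\nu\Lambda^{-c}.
\]
These estimates are unaffected by taking $\xi,\xi'$ independent, since this changes the covariance only by a smooth kernel. They imply $\mathbb P(-\Re V_j>t)\le C\exp(-ce^{ct^{1/\nu}})$. Hence
\begin{equation}\label{nelson}
\|e^{-V_j}\|_p\le\exp\big(C_\ell(\log p)^\nu\big)\qquad(p\ge2).
\end{equation}

The variables $V_j$ and $V_j'$ have the same law, and $\|V_j\|_2\le C_\ell\delta$. Therefore
\[
\|\Phi_j-\mathbb E_{j,r}\Phi_j\|_p\le2\|V_j-V_j'\|_{2p}\|e^{-V_j}\|_{2p}\le C_\ell\,\delta\,e^{C_\ell(\log p)^\nu}e^{-c\ell r}.
\]
The norm of $\Phi_j-1$ obeys the same bound with $r=0$. If $e^{-c\ell}\le\epsilon^3$, summation over $r$ gives $\tn{\Phi_j-1}_j\le C_\ell\delta$. This proves the first assertion.

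The decay of the kernels also gives $\|Q_{jk}\|_2\le Ce^{-c\ell d}$ with $d=d(\{j,k\})$. Since $Q_{jk}$ is quadratic, for large $\ell$ we have
\[
\|e^{-Q_{jk}}-1\|_{p_d}\le Cp_d\|Q_{jk}\|_2\le\epsilon^d .
\]

Now expand \eqref{kernel} in the functions $e^{-Q_{jk}}-1$ and $(\mathbb E_{j,r}-\mathbb E_{j,r-1})(\Phi_j-1)$. Each of them, say $f$, depends on an arc of $d_f$ cells and satisfies $\|f\|_{p_{d_f}}\le\epsilon^{d_f}$. At most $Cd$ of the arcs of length $d$ contain a given cell. For large $C_0$, the sum of $1/p_{d_f}$ over the arcs containing a cell is thus at most $1/2$. Under this condition, Finner's form of H\"older's inequality for independent variables \cite{Fi} states that
\[
\Big\|\prod f\Big\|_2\le\prod\|f\|_{p_{d_f}} .
\]
Group the factors of each term into components of overlapping arcs. The expectation $\mathbb E_\beta$ factorizes over the components. The components with union $X$ add up to a kernel $K(X)$ with
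\[
\|K(X)\|_{HS}\le\epsilon^{|X|/2}\prod_{f\text{ within }X}(1+\epsilon^{d_f/2})\le(2\epsilon^{1/2})^{|X|}.\qedhere
\]
\end{proof}

By the same estimates and dominated convergence, the activities $K(X)$ are continuous in $y$, holomorphic in $\theta$ and smooth in $\lambda\ge0$. They converge as $N\to\infty$, uniformly in these parameters.

\subsection{Removal of the vacuum}

\begin{lemma}\label{l:stack}
Consider a product of $k\ge1$ polymer operators of small size $\epsilon$ with background $\Pi$. Multiply it on each side by at most two polymer operators of size $\epsilon$ with background $1$. Uniformly in $k$, the result has the form
\[
c\,\exp\sum_{X\cup Y\ne\emptyset}g_{X,Y},\qquad c\ne0,\quad \|g_{X,Y}\|\le\epsilon^{d(X\cup Y)/2}.
\]
\end{lemma}

\begin{proof}
Expand all factors. Link two activities if they share a cell and their positions in the product differ by at most two. Since $\Pi$ has rank one, each term factorizes over the connected components. A component in the interior contributes a number. A component that reaches an end contributes a vector or a kernel. Distinct components occupy distinct input cells and distinct output cells, so their tensor product is their product in the commutative algebra of kernels. The norm $\sum\|g_{X,Y}\|$ is submultiplicative on this algebra.

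Contracting tensors does not increase the product of their Hilbert-Schmidt norms. A component with activities on $X_1,X_2,\dots$ therefore has norm at most $(2\epsilon)^D$, where $D=\sum d(X_i)$. We have obtained a polymer gas with values in a commutative Banach algebra. It satisfies the Koteck\'y-Preiss condition \cite{KP}, even after the activities are multiplied by $\epsilon^{-D/2}$. Its logarithm is thus an absolutely convergent sum over clusters. The clusters through any given site have total norm at most $1$ with the weight $\epsilon^{-D/2}$. A cluster contributing to $g_{X,Y}$ has $D\ge d(X\cup Y)$, which proves the bound.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:A}]
Let $\sT=\sT(\ell,0)$. By Lemma \ref{l:stack}, $\sT^k1$ is a multiple of $\exp G_k$. Only clusters of height of order $k$ depend on $k$. Hence $G_k$ converges to some $G=\sum G_X$, and $\sT e^G=\Lambda e^G$ with $\Lambda\ne0$.

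We also write $e^{\pm G}$ for multiplication by these elements. These are polymer operators with background $1$. Put $\sT_1=e^{-G}\sT e^G$, so that $\sT_11=\Lambda1$. Applying the lemma to $(\sT_1^t)^k1=(e^G)^t(\sT^t)^k1$ gives in the same way an element $\tilde G$ with $\sT_1^te^{\tilde G}=\Lambda e^{\tilde G}$. Define
\[
\cW=(e^{\tilde G})^te^{-G},\qquad A(y)=\cW\,\sT(y)\,\cW^{-1}\big/\big(1,\cW\,\sT(y)\,\cW^{-1}1\big).
\]
By the lemma, $A(y)=\exp\sum g_{X,Y}$ for $y\in[\ell,2\ell]\times[0,\ell]$.

The operator $A(\ell,0)$ and its transpose fix $1$. Applying a kernel to $1$ is an algebra homomorphism, so $g_{X,\emptyset}=g_{\emptyset,Y}=0$. By \eqref{schur}, the powers of $A(\ell,0)$ converge to the projection onto $1$. Every $A(y)$ commutes with this projection, and therefore has the same form. The semigroup law and the relation with $U$ are inherited from $\sT(y)$. For real $\theta$, the projection onto $1$ is the transform under $\cW$ of the ground state projection.

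We turn to insertions. Replace $\Phi_j$ by $\Phi_j+s_j\Psi_j$ for $j$ in a finite set $J$, keeping $\cW$ and the normalization fixed. For $|s_j|\,\tn{\Psi_j}_j\le1/2$, both lemmas still apply. The logarithm changes only by clusters through $J$. So $A(\ell,0)$ is multiplied by a kernel of norm at most $e^{C|J|}$. This kernel is affine in each $s_j$. By Cauchy's estimates, the coefficient of $\prod_{j\in J}s_j$ has norm at most $\prod_{j\in J}C\tn{\Psi_j}_j$. Thus replacing $\Phi_j$ by $\Phi_j+\Psi_j$ for arbitrary $\Psi_j$ gives $\gamma\cdot A(\ell,0)$, where
\begin{equation}\label{ins}
\sum_{X,Y}\|\gamma_{X,Y}\|\le\prod_j\big(1+C\tn{\Psi_j}_j\big).
\end{equation}
Moreover, $\gamma$ is continuous with respect to $\sum_j\tn{\Psi_j}_j$. If only finitely many $\Psi_j$ are nonzero, the argument also works with the submultiplicative weight $100^{d(X\cup Y\cup\{0\})}$.

After cutting the test functions along the boxes, each insertion in (iii) is a finite sum of such replacements. Indeed, let $Y_0$ be a real linear function and $Y$ a polynomial of the field in box $j$. Then \eqref{resample} and \eqref{nelson} give
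\[
\tn{(e^{iY_0}-1)\Phi_j}_j\le C\|Y_0\|_2,\qquad \tn{Ye^{iY_0}\Phi_j}_j\le C\|Y\|_2(1+\|Y_0\|_2).
\]

As $N\to\infty$, all kernels $g_{X,Y}$ and $\gamma_{X,Y}$ converge, with uniform summable bounds. So do the matrix elements of finite products of the operators. Together with Proposition \ref{p:gs}, this proves (i)--(iii).

For (iv), write $F$ as a finite sum of products of functions $F_1,\dots,F_k$ in successive strips. Let $\zeta_F$ be the component in $\fH$ of the corresponding sum of vectors $A_{F_1}\cdots A_{F_k}1$. Define $\eta_F$ by reflection and transposition. Then \eqref{corr} follows from (iii).

For $s\ge0$, the test functions of $F^s$ meet $O(e^{2s})$ boxes and have $L^2$ norm $O(e^{-2s})$ in each. For $s\le0$, they meet boundedly many boxes and have $L^2$ norm $O(e^{|s|})$. Since $A(\ell,0)$ is a contraction for $\|\cdot\|_1$, \eqref{ins} gives $\|\zeta_{F^s}\|_1\le Ce^{C|s|}$ and continuity in $s$. The same applies to $\eta_F$.
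\end{proof}

\appendix
\section{Density of the local vectors}

It remains to show that the $\zeta_F$ and $\eta_F$ are dense for complex $\theta$. This excludes spectrum of $A$ that the Schwinger functions do not see.

Let $\mathfrak Q_\kappa$ be the space of sums $O=\sum_rO_r$ with $\sum_r\kappa^r\|O_r\|<\infty$, where $O_r$ acts on the cells in $[-r,r]$. In $e^{\mp G}O_re^{\pm G}$, all terms $G_X$ that do not meet $[-r,r]$ cancel. Give each remaining term the weight $\kappa^{d(X)}$. For $\kappa\le8$ and small $\epsilon$, their total norm is at most a small multiple of $2r+1$. The same holds for $\tilde G$. Hence the maps
\[
O\mapsto\cW^{\pm1}O\cW^{\mp1}
\]
have limits as $N\to\infty$ which are bounded from $\mathfrak Q_{2\kappa}$ to $\mathfrak Q_\kappa$, for $\kappa=2,4$.

In particular, every bounded operator on finitely many cells has the form $\cW O\cW^{-1}$ with $O\in\mathfrak Q_4$. The map $O\mapsto O1$ is bounded from $\mathfrak Q_2$ to $\|\cdot\|_1$. So the vectors
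\begin{equation}\label{Ovec}
\cW O\cW^{-1}1,\qquad O\text{ bounded and acting on finitely many cells},
\end{equation}
are dense. By dominated convergence, they are continuous under bounded strong convergence of $O$ on a fixed set of cells. By Kaplansky's density theorem, we may therefore restrict $O$ to Weyl operators of $\xi$ with smooth, compactly supported test functions.

In terms of the field, such an operator is $O=e^{i\phi(f)}e^{i\pi(h)}$, with $f,h$ smooth and exponentially decaying. Let $k(\tau,x)=\chi(\tau)h(x)$, where $\chi$ is smooth, equal to $1$ near $0$, and equal to $0$ near $\ell$. Shift the field by $k$ in the Feynman-Kac-Nelson formula. Since $\partial_\tau k=0$ at $\tau=0$, there is no boundary term. We find that $O\sT$ is a nonzero multiple of $\sT$ with the insertion
\[
e^{i\phi(0,f)}\exp\big(-\phi((\mu^2-\Delta)k)-V(\phi+k)+V(\phi)\big)=\prod_je^{iY_j^0+Y_j},\qquad V=\sum_jV_j .
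\]
Here $Y_j^0$ is real and linear in the field in box $j$. The term $Y_j$ is the integral over box $j$ of a Wick polynomial whose degree is lower than that of $V_j$. The coefficients of both decay exponentially in $|j|$. In particular, \eqref{nelson} also holds for $e^{2|Y_j|-V_j}$.

By \eqref{resample} and the continuity stated after \eqref{ins}, we can now make three approximations. First, keep only finitely many $j$. Second, replace each $e^{Y_j}$ by a Taylor polynomial. Third, approximate $Y_j$ and $Y_j^0$ in $L^2$ by polynomials of the same degree in fields smeared with smooth functions supported inside box $j$. The resulting insertions belong to $\fF$.

Thus the component in $\fH$ of every vector \eqref{Ovec} is a $\|\cdot\|_1$ limit of vectors $\zeta_F$. The same argument, applied to $\sT O$ and $(\cW O\cW^{-1})^t1$, proves the density of the $\eta_F$. \qed

\end{document}
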